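# Estimation in spin glasses: any number of parameters, in or out of equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterjee proved that the inverse temperature of a spin glass can be estimated from one configuration when the interaction matrix has bounded operator norm. He asked for a multiparameter theory. We give one under the same norm condition. The key result is that a fixed power of the pseudolikelihood ratio has expectation at most one, at every temperature. Consequently, the error of the maximum pseudolikelihood estimator over an arbitrary family is bounded by the metric entropy of the family. The bound extends to an oracle inequality that assumes nothing about the law of the data. In particular, it covers systems that are far from having reached equilibrium. We also show that the Sherrington–Kirkpatrick Gibbs measure on $N$ spins can be learned in polynomial time, at every temperature, to Kullback–Leibler error $\varepsilon^2$ from $O(N^2/\varepsilon^2)$ samples, and that this is optimal.

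## 1. Introduction and main results

**1.1. The problem.** Let $\theta=(J,h)$, where $J$ is a symmetric $N\times N$ matrix with zero diagonal and $h\in\mathbb R^N$. The associated Gibbs measure on $\{-1,1\}^N$ is
$$P_\theta(\tau)\propto\exp\big(\tfrac12\,\tau\cdot J\tau+h\cdot\tau\big).$$
We observe one configuration $\sigma$ and wish to fit a parameter from a given set $\Theta$. Several independent observations are a special case, in which $J$ is block diagonal.

Chatterjee [7] treated the family $\{(\beta J_1,0)\}$. Besides an identifiability condition, he assumed only that the operator norm $\|J_1\|$ is bounded. This assumption admits the Sherrington–Kirkpatrick (S–K) and Hopfield models at all temperatures. He posed the extension to several parameters as his main open problem ([7], Section 1.6).

There is a second difficulty. At low temperature, neither a physical system nor a simulation can be expected to reach equilibrium. A useful theory should therefore not require the law of $\sigma$ to be close to any $P_\theta$ in total variation.

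**1.2. The estimator and the loss.** The local field at site $i$ is $m_i=(J\sigma+h)_i$. Under $P_\theta$, the law of $\sigma_i$ given the other spins is $q(\cdot,m_i)$, where $q(s,m)=e^{sm}/(2\cosh m)$. Besag's maximum pseudolikelihood estimator [2] is any maximizer $\hat\theta$ over $\Theta$ of
$$\mathrm{PL}(\theta)=\prod_{i=1}^N q(\sigma_i,m_i).$$

Let $\theta'=(J',h')$ have local fields $m_i'$. We measure its distance from $\theta$ by
$$\rho(\theta',\theta)=\sum_i(\tanh m_i'-\tanh m_i)^2+\sum_{i,j}\frac{(J'_{ij}-J_{ij})^2}{\cosh^2m_i\,\cosh^2m_j}.$$
The first sum is the error in predicting each spin from the rest. The second is a squared Frobenius distance that discounts spins frozen by a large field. Some discount is needed, since the coupling between two frozen spins may leave no trace in the data.

Write $|\cdot|$ for the Euclidean norm. Suppose that $\|J\|,\|J'\|\le K$ and $|h|\le K\sqrt N$. Then at most $4K^2N/M^2$ sites have $|m_i|>M$, so
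$$\|J'-J\|_F^2\le\cosh^4(M)\,\rho(\theta',\theta)+32K^4N/M^2\qquad(M>0).\tag{1}$$
The last term can be omitted if $\max_i|m_i|\le M$.

Let $\mathcal N(\Theta,\varepsilon)$ be the least size of an $\varepsilon$-net in $\Theta$ for the norm $\|J\|+N^{-1/2}|h|$, and put
$$\operatorname{Ent}(\Theta)=\inf_{\varepsilon>0}\{\log\mathcal N(\Theta,\varepsilon)+N\varepsilon\}.$$
Finally, for any probability measure $\nu$ on $\{-1,1\}^N$, define
$$I(\nu\mid\theta)=\sum_i\mathbb E_\nu\,\mathrm{KL}\big(\nu(\sigma_i\in\cdot\mid\sigma_j,\,j\ne i)\,\big\|\,q(\cdot,m_i)\big).$$
This compares only the one-site conditional laws of $\nu$ and $P_\theta$. It can be tiny when the two measures are nearly singular.

**1.3. An oracle inequality.** Our main result is the following.

**Theorem 1.1.** *For each $K\ge1$ there is a constant $C$, depending only on $K$, with the following property. Let $\Theta$ be any compact set of parameters with $\|J\|\le K$, and let $\theta\in\Theta$.*

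(a) *If $\sigma\sim P_\theta$, then for all $x>0$,*
$$\mathbb P\{\rho(\hat\theta,\theta)>C(\operatorname{Ent}(\Theta)+x)\}\le e^{-x}.$$

(b) *If $\sigma$ has an arbitrary law $\nu$, then*
$$\mathbb E\,\rho(\hat\theta,\theta)\le C\big(\operatorname{Ent}(\Theta)+I(\nu\mid\theta)\big).$$

Let $\hat m_i$ be the fitted local fields. Part (b) and Pinsker's inequality show that every random binary vector satisfies
$$\mathbb E\sum_i\big(\tanh\hat m_i-\mathbb E(\sigma_i\mid\sigma_j,\,j\ne i)\big)^2\le C'\Big(\operatorname{Ent}(\Theta)+\min_{\theta\in\Theta}I(\nu\mid\theta)\Big).$$
This is the form of the classical risk bounds for independent data [1, 19]. Here it holds for one observation with arbitrary dependence.

Several extensions of [7] are known. Bhattacharya and Mukherjee [3] refined the one-parameter rates. Ghosal and Mukherjee [13] estimated temperature and field together, for nonnegative matrices with bounded row sums. Chen, Sen and Wu [8] did so under an operator norm bound and a Hessian condition, which they verified for random couplings. An early tail bound for multiparameter pseudolikelihood ratios appears in Chatterjee's thesis ([6], Theorem 3.8).

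The result closest to ours is due to Dagan, Daskalakis, Dikkala and Kandiros [9]. They bound the Frobenius error by the metric entropy, with a constant exponential in the *width* $\max_i\sum_j|J_{ij}|$. The S–K model has width of order $\sqrt N$, so it is excluded. Daskalakis, Kandiros and Yao [10] allow bounded operator norm, but then require a modified log-Sobolev inequality, which is a rapid mixing condition.

In zero field, the width bounds both $\|J\|$ and $\max_i|m_i|$. Part (a) therefore contains the entropy bound of [9], apart from the value of the constant. The lower bounds in [9] show that the entropy term cannot be improved in general. We know of no earlier result like part (b).

The main step of the proof shows that, for some $\lambda=\lambda(K)>0$,
$$\mathbb E_\theta\left(\frac{\mathrm{PL}(\theta')}{\mathrm{PL}(\theta)}\right)^{\lambda}\le1\qquad\text{whenever }\|J\|,\|J'\|\le K.\tag{2}$$
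Thus a power of the pseudolikelihood can be used like a true likelihood. For example, fix a prior $\pi$ on $\Theta$. The set of $\theta$ for which $\int(\mathrm{PL}(\theta')/\mathrm{PL}(\theta))^\lambda\,d\pi(\theta')\le1/p$ is a confidence set of level at least $1-p$, for every $N$. Compare [18] for true likelihoods.

**1.4. Application to linear families.** For exponential families we obtain the parametric rate with no logarithmic loss. Let
$$\theta(u)=(J_0+A_u,\ h_0+b_u),\qquad u\in\mathbb R^k,$$
where $A_u$ and $b_u$ are linear in $u$. Let $\hat u$ maximize $\mathrm{PL}(\theta(u))$ over $\mathbb R^k$. We count the error as infinite if there is no maximizer. Identifiability is measured by the observable quantity
$$\gamma(\sigma)=\min_{|u|=1}\frac1N\Big(\|A_u\|_F^2+\sum_i\min\{(A_u\sigma+b_u)_i^2,1\}\Big).$$

**Theorem 1.2.** *Suppose that $\|A_u\|\le K|u|$ and $|b_u|\le K\sqrt N|u|$ for all $u$. Let $\theta=\theta(u_*)=(J,h)$ satisfy $\|J\|\le K$ and $|h|\le K\sqrt N$. For $\gamma>0$, put*
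$$X=N\min\{|\hat u-u_*|^2,1\}\,\mathbf 1\{\gamma(\sigma)\ge\gamma\}.$$
*There is $C=C(K,\gamma)$ such that $P_\theta\{X>C(k+x)\}\le e^{-x}$ for all $x>0$, and $\mathbb E_\nu X\le C(k+I(\nu\mid\theta))$ for every law $\nu$.*

The error is thus $O(\sqrt{k/N})$, for $k$ as large as a small multiple of $N$. This answers Chatterjee's question. Here are three cases in which $\gamma(\sigma)$ is bounded below.

1. Suppose that $A_u=\sum_a u_aJ_a$, and that the eigenvalues of the Gram matrix $(N^{-1}\operatorname{tr}J_aJ_b)$ are bounded below. Then the first term of $\gamma(\sigma)$ suffices.
2. Suppose that $A_u=u_1J_1$ and $b_u=u_2\mathbf 1$, with $\|J_1\|_F^2\ge cN$. Use the first term if $|u_1|\ge1/(8K)$, and the second otherwise. So temperature and field can be estimated jointly for every such deterministic matrix.
3. In the setting of [7], Lemma 2.5 there gives $\sum_i|(J_1\sigma)_i|\ge cN$ with high probability. As $|J_1\sigma|^2\le K^2N$, the second term is bounded below. This recovers the main theorem of [7].

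**1.5. Application to data out of equilibrium.** Suppose that $\|J\|\le K$ and $|h|\le K\sqrt N$. Let $Q_i$ be the kernel that resamples $\sigma_i$ from $q(\cdot,m_i)$. Run the Glauber dynamics, which applies each $Q_i$ at rate one, from any initial state. Its law $\nu_t$ satisfies
$$-\frac{d}{dt}\mathrm{KL}(\nu_t\|P_\theta)=\sum_i\big[\mathrm{KL}(\nu_t\|\nu_tQ_i)+\mathrm{KL}(\nu_tQ_i\|\nu_t)\big]\ge I(\nu_t\mid\theta).$$
Moreover $\mathrm{KL}(\nu_0\|P_\theta)\le(3K+\log2)N$, and $I(\nu\mid\theta)=\sum_i\mathrm{KL}(\nu\|\nu Q_i)$ is convex in $\nu$. Hence the law $\nu$ of one snapshot, taken at a uniform time in $[0,T]$, satisfies
$$I(\nu\mid\theta)\le4KN/T.$$
This is the local stationarity argument of [15].

Theorem 1.2 now gives squared error of order $k/N+1/T$. So *one snapshot after about $N$ sweeps gives $\sqrt N$-consistency*, however long the mixing time may be. Learning models of bounded width from many metastable samples was studied in [14].

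All the couplings can be estimated in the same way. Take $n$ independent snapshots, and let $\Theta$ consist of the block diagonal copies of all $(J,h)$ obeying the two norm bounds. The choice $\varepsilon=N/n$ gives $\operatorname{Ent}(\Theta)\le CN^2\log(2+n/N)$. By Theorem 1.1(b) and (1), $N^{-1}\mathbb E\|\hat J-J\|_F^2\to0$ as soon as $n/N\to\infty$ and $T\to\infty$.

**1.6. Application to the S–K model.** Let $J_{ij}=\beta g_{ij}/\sqrt N$ for $i<j$, where the $g_{ij}$ are independent standard Gaussians, and let $h_i\equiv h$. Suppose that all parameters are unknown. We want to learn the measure $P_\theta$ itself from $n$ independent samples. This is delicate at low temperature, where a small bias in the couplings can give a rare state most of the mass.

We use a form of Quenouille's jackknife [16]. Split the samples into seven equal groups, discarding at most six samples. For each site $i$ and each nonempty $S\subseteq\{1,\dots,7\}$, let $\hat m_i^S$ be the affine function $m$ of $(\tau_j)_{j\ne i}$ that maximizes $\prod q(\sigma_i,m(\sigma))$. The product runs over the samples in the groups indexed by $S$. This is a logistic regression. Define $\hat J$ and $\hat h$ by
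$$(\hat J\tau+\hat h)_i=\sum_Sc_S\,\hat m_i^S(\tau),\qquad c_S=\frac{(-1)^{7-|S|}|S|^7}{7!},\tag{3}$$
and let $\hat P(\tau)\propto\exp(\frac12\tau\cdot\hat J\tau+\hat h\cdot\tau)$. Computing these parameters takes $127N$ concave maximizations in $N$ variables.

**Theorem 1.3.** *Fix $\beta>0$, $h\in\mathbb R$ and $p\in(0,1)$. There are $C,c>0$ such that, for all large $N$ and all $n\ge CN^2$, the following hold. Probabilities refer to both the couplings and the samples.*

(a) *With probability at least $1-p$, $\ \mathrm{KL}(P_\theta\|\hat P)\le CN^2/n$.*

(b) *For every estimator $Q$, with probability at least $1-p$,*
$$\mathrm{KL}(P_\theta\|Q)\ge\sum_\tau\Big(\sqrt{P_\theta(\tau)}-\sqrt{Q(\tau)}\Big)^2\ge cN^2/n.$$

In particular, $O(N^2/\varepsilon^2)$ samples give total variation error $\varepsilon$. This rate was known for an estimator requiring exponential time [11]. Polynomial time algorithms were given by Gaitonde and Mossel [12] for $\beta<1$, and by Chandrasekaran and Klivans [5] for all $\beta$. As computed in [10], their bounds are $\tilde O(N^9/\varepsilon^8)$ samples. The bound of [10] is $\tilde O(N^4/\varepsilon^2)$, for $\beta$ up to about $0.295$.

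**1.7. Open problems.** Our constants deteriorate exponentially in $K$. It would be useful to know the best $\lambda(K)$ in (2). It is also natural to ask for Theorem 1.1 in mixed $p$-spin models, and for Theorem 1.3(a) without the jackknife.

**1.8. A counterexample.** The bound on $\|J\|$ cannot be dropped, even if the local fields are of order one. Let $N$ be even, let $J_{ij}=-1$ for $i\ne j$, and let $h=u\mathbf 1$ with $|u|\le3$. Then $\operatorname{Ent}(\Theta)=O(\log N)$. When $u=0$, the event $\sum_i\sigma_i=2$ has probability bounded below. On this event the score equation is
$$(N/2+1)\tanh(u-1)+(N/2-1)\tanh(u-3)=2.$$
So $\hat u\to2$, and the loss is of order $N$.

## 2. A finite sample inequality and proofs

Fix $\theta=(J,h)$ with $\|J\|\le K$, and write $P=P_\theta$. A *candidate* is a pair $\theta'=(J',h')$ in which $J'$ has zero diagonal and $\|J'\|\le K$. We do not require $J'$ to be symmetric. Put $L(\theta')=\log(\mathrm{PL}(\theta')/\mathrm{PL}(\theta))$. Unless we say otherwise, constants depend only on $K$, including those implicit in $\lesssim$ and $O(\cdot)$.

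**Theorem 2.1.** *There are $\lambda,c,C>0$ with the following property. For any finitely supported probability measure $\pi$ on candidates, let*
$$Z=\log\sum_{\theta'}\pi(\theta')\exp\big(\lambda[L(\theta')+c\rho(\theta',\theta)]\big).$$
*Then* (a) $\mathbb E_Pe^Z\le1$, *and* (b) $\mathbb E_\nu Z\le C\,I(\nu\mid\theta)$ *for every law $\nu$.*

We first deduce Theorems 1.1 and 1.2.

*Proof of Theorem 1.1.* The function $L+c\rho(\cdot,\theta)$ is $O(N)$-Lipschitz on $\Theta$. Indeed, each summand of $L$ and of the first sum in $\rho$ is $4$-Lipschitz in $m_i'$. The second sum in $\rho$ is the square of a seminorm of $J'-J$ that is bounded by $\sqrt N\|J'-J\|$.

Let $\pi$ be uniform on a smallest $\varepsilon$-net. Since $L(\hat\theta)\ge0$, the net point closest to $\hat\theta$ gives
$$\lambda c\,\rho(\hat\theta,\theta)\le Z+\log\mathcal N(\Theta,\varepsilon)+O(N\varepsilon).$$
Now apply Theorem 2.1, with Markov's inequality for part (a), and optimize over $\varepsilon$. $\square$

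*Proof of Theorem 1.2.* Here constants may also depend on $\gamma$. Write $L(u)$ and $\rho(u)$ for the values at $\theta(u_*+u)$. The function $L$ is concave, and its Hessian has norm at most $4K^2N$.

Suppose that $\gamma(\sigma)\ge\gamma$. As in (1), deleting the sites with $|m_i|>M$ reduces the expression defining $\gamma(\sigma)$ by $O(M^{-2})$. Also,
$$|\tanh(m+a)-\tanh m|\ge e^{-2}\operatorname{sech}^2(m)\min\{|a|,1\}.$$
Taking $M$ large, we find $c_1>0$ such that $c\rho(u)\ge2c_1N|u|^2$ for $|u|\le1$.

Fix $\eta<\min\{1/2,c_1/(8K^2)\}$, and let $\mathcal V$ be an $\eta$-net of the unit sphere with $|\mathcal V|\le(3/\eta)^k$. Put $s_j=2^j/\sqrt N$. For each $j\ge1$ with $s_j\le1$ and each $v\in\mathcal V$, let $\pi$ give mass $2^{-j-1}/|\mathcal V|$ to $s_jv$. Put the remaining mass at $0$, so that $Z\ge-\log2$. We use Theorem 2.1 with $2K$ in place of $K$.

Suppose that $s_j\le1$ and $4^j\ge C_1(k+Z_+)$, where $C_1$ is large. The definition of $Z$ then gives
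$$L(s_jv)\le-c_1Ns_j^2\qquad\text{for all }v\in\mathcal V.$$
By the Hessian bound, $\nabla L(0)\cdot v\le2K^2Ns_j$ for all $v\in\mathcal V$. Hence $|\nabla L(0)|\le4K^2Ns_j$, and $|\nabla L|\le8K^2Ns_j$ on the ball of radius $s_j$. By the choice of $\eta$, $L$ is negative on the whole boundary of this ball. Since $L$ is concave and $L(0)=0$, maximizers exist and all lie in the ball.

Taking the least $j$ with $4^j\ge C_1(k+Z_+)$, we get $X\le4C_1(k+Z_+)$. If this $j$ has $s_j>1$, the same bound follows from $X\le N$. Both assertions now follow from Theorem 2.1. $\square$

We turn to Theorem 2.1. The starting point is the one-site integration by parts that underlies Chatterjee's use of Stein's method [6, 7]. We apply it under an *arbitrary* law $\nu$, and show that every error can be charged to $I(\nu\mid\theta)$ (Lemmas 2.2–2.5). We then take $\nu$ to be an exponential tilt. For such a law, $I(\nu\mid\theta)$ is in turn bounded by a small multiple of the quantities being estimated, and the inequalities close.

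Fix a candidate $\theta'$, and put $A=J'-J$. Define
$$t_i=\tanh m_i,\qquad w_i=\operatorname{sech}^2m_i,\qquad r_i=\sigma_i-t_i,$$
$$a_i=m_i'-m_i,\qquad e_i=\tanh m_i'-t_i,\qquad \ell_i=\log\frac{q(\sigma_i,m_i')}{q(\sigma_i,m_i)}.$$
For a function $G$ on the cube, let $\partial_iG=\frac12(G|_{\sigma_i=1}-G|_{\sigma_i=-1})$.

Two facts will be used repeatedly. First, let $B$ be $J$, $J'$, $A$ or one of their transposes. The rows and columns of $B$ have Euclidean norm $O(1)$. Hence any matrix with entries $O(B_{ij}^2)$ has bounded absolute row and column sums, and so has bounded operator norm. Second, a bounded change in $m$ changes $\operatorname{sech}^2m$ and $1\pm\tanh m$ by bounded factors. Thus, for $i\neq j$, both $w_i$ and $|r_i|$ change by bounded factors as $\sigma_j$ moves in $[-1,1]$.

Following a standard device from likelihood theory [4], we average the two conditional laws. Define $\bar a_i$ by $\tanh(m_i+\bar a_i)=t_i+e_i/2$. Then $\bar q_i=q(\cdot,m_i+\bar a_i)$ is the average of $q_i=q(\cdot,m_i)$ and $q(\cdot,m_i')$. With
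$$\varphi(x)=2\log\frac{1+e^x}{2}=x+2\log\cosh\frac x2,$$
we have $\varphi(\ell_i)=2\log(\bar q_i(\sigma_i)/q_i(\sigma_i))$ and $\partial_i\varphi(\ell_i)=2\bar a_i$. Put
$$d_i=\chi^2(q_i\|\bar q_i)=\tfrac14e_i^2\cosh^2(m_i+\bar a_i)=w_i\sinh^2\bar a_i,$$
$$D=\sum_id_i,\qquad W=\sum_{i,j}w_iw_jA_{ij}^2.$$
The number $\bar a_i$ is increasing in $a_i$, and $|\bar a_i|\ge|a_i|/(2e^2)$ when $|a_i|\le1$. Therefore
$$e_i^2+w_i\min\{a_i^2,1\}\lesssim d_i.\tag{4}$$

Until the end of Lemma 2.5, $\nu$ is any law with full support, $\mathbb E=\mathbb E_\nu$ and $I=I(\nu\mid\theta)$. Let $\mathbb E_i$ denote expectation given $(\sigma_j)_{j\ne i}$. Let $t_i+\delta_i$ and $v_i$ be the conditional mean and variance of $\sigma_i$. Let $I_i$ be the divergence of its conditional law from $q_i$, so that $I=\mathbb E\sum_iI_i$. Then
$$\delta_i^2\le2I_i,\qquad w_i\lesssim v_i+I_i,\qquad v_i+\mathbb E_i|r_i|\lesssim w_i+I_i.\tag{5}$$
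The first bound is Pinsker's inequality. For the others, recall that $I_i$ dominates the squared Hellinger distance. So the probability of either sign under one of the two laws is at most twice its probability under the other, plus $2I_i$. The variance of a sign is comparable to the smaller of its two probabilities, and $|r_i|$ has mean $w_i$ under $q_i$. This proves (5).

Every $G$ is affine in $\sigma_i$, which gives the integration by parts formula
$$\mathbb E(r_iG)=\mathbb E(\delta_iG+v_i\,\partial_iG).\tag{6}$$

For fixed $m$, put $\Lambda(z)=\log\cosh(m+z)-\log\cosh m-z\tanh m\ge0$. If a law $\tilde q$ on $\{-1,1\}$ has mean $\tanh m+\delta$, the variational formula for relative entropy gives
$$z\delta-\Lambda(z)\le\mathrm{KL}(\tilde q\,\|\,q(\cdot,m))\qquad\text{for all }z.\tag{7}$$

**Lemma 2.2.** $\ \mathbb E\sum_i\varphi(\ell_i)\le-\frac16\mathbb ED+24I.$

*Proof.* We have $\mathbb E_i\varphi(\ell_i)=-2\,\mathrm{KL}(q_i\|\bar q_i)+2\bar a_i\delta_i$. Since $q_i\le2\bar q_i$,
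$$\mathrm{KL}(q_i\|\bar q_i)\ge\sum_{s=\pm1}\frac{(q_i(s)-\bar q_i(s))^2}{\big(\sqrt{q_i(s)}+\sqrt{\bar q_i(s)}\big)^2}\ge\frac{d_i}6.$$
At $m=m_i$ we have $\Lambda(z)\le\Lambda(z)+\Lambda(-z)=\log(1+w_i\sinh^2z)$. Hence $\Lambda(\bar a_i/12)\le d_i/144$, and (7) gives $2\bar a_i\delta_i\le24I_i+d_i/6$. Sum over $i$. $\square$

The cost of changing a local field $m$ by an amount $f$ will be measured by
$$\omega(m,f)=f\big(\tanh(m+f)-\tanh(m-f)\big)=\frac{f\sinh2f}{\cosh^2m+\sinh^2f}.$$
This function is even in $f$ and increasing in $|f|$. It dominates $f(\tanh(m+f)-\tanh m)$, which is the symmetrized divergence between $q(\cdot,m+f)$ and $q(\cdot,m)$. Moreover,
$$\omega(m,f)\le\min\{2f^2,\ \operatorname{sech}^2(m)\sinh^2(2f)\},\tag{8}$$
$$\operatorname{sech}^2(m\pm f)\le2\operatorname{sech}^2m+2\omega(m,f).\tag{9}$$
For (9), note that $|\operatorname{sech}'|\le\operatorname{sech}$. The Cauchy–Schwarz inequality then gives $|\operatorname{sech}(m\pm f)-\operatorname{sech}m|^2\le\omega(m,f)$.

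**Lemma 2.3.** *Let $B=A$ or $A^{\mathsf T}$. For all sufficiently small $\mu>0$,*
$$\mathbb E\sum_j\omega(m_j,\mu(Br)_j)\lesssim\mu^2(\mathbb EW+I).$$
*Consequently, $\mathbb E\sum_jw_j(Br)_j^2\lesssim\mathbb EW+I$.*

*Proof.* Let $x=Br$ and $\psi(m,x)=\mu^{-1}(\tanh(m+\mu x)-\tanh(m-\mu x))$. Put
$$z_j=\psi(m_j,x_j),\qquad U_j=x_jz_j=\mu^{-2}\omega(m_j,\mu x_j),\qquad U=\sum_jU_j,$$
$$s_j=4(w_j+\mu^2U_j),\qquad y_j=\sum_i(w_i+v_i)(A_{ij}^2+A_{ji}^2).$$
We have $y_j\lesssim1$, and by (5),
$$\mathbb E\sum_jw_jy_j\lesssim\mathbb EW+I.\tag{10}$$
By (9), the derivative $\psi_x(m_j,\cdot)$ is at most $\min\{2,s_j\}$ on $[-|x_j|,|x_j|]$. Hence
$$z_j^2\le\min\{2,s_j\}\,U_j.\tag{11}$$
Since $U=\sum_{i,j}r_iB_{ji}z_j$, formula (6) gives
$$\mathbb EU=\mathbb E(z\cdot B\delta)+\mathbb E\sum_{i,j}v_iB_{ji}\,\partial_iz_j.\tag{12}$$
By (5) and (11), the first term is $O(\sqrt{I\,\mathbb EU})$.

For the second term, observe that
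$$\partial_ix_j=B_{ji}-\sum_kB_{jk}\,\partial_it_k,\qquad\partial_it_k=w_k\big(J_{ki}+O(J_{ki}^2)\big).$$
The matrix with entries $J_{ki}+O(J_{ki}^2)$ has bounded norm. Therefore
$$\sum_i(\partial_ix_j-B_{ji})^2\lesssim\sum_kB_{jk}^2w_k^2\le y_j.\tag{13}$$
In particular, flipping $\sigma_i$ changes $x_j$ by $O(1)$. We have $|\psi_m|\le2|\psi|$, and $\psi_x$ changes by a bounded factor under bounded changes of its arguments. Moving first $m_j$ and then $x_j$, we obtain
$$|\partial_iz_j|\lesssim|z_j||J_{ji}|+s_j|\partial_ix_j|.$$
The Cauchy–Schwarz inequality, (13) and (11) now give
$$\Big|\sum_iv_iB_{ji}\,\partial_iz_j\Big|\lesssim|z_j|\sqrt{y_j}+s_jy_j\le\sqrt{U_js_jy_j}+s_jy_j.$$

Put $Y=\mathbb E\sum_js_jy_j$. Then (12) yields $\mathbb EU\lesssim\sqrt{(I+Y)\,\mathbb EU}+Y$. Using (10), we conclude that
$$\mathbb EU\lesssim I+Y\lesssim I+\mathbb EW+\mu^2\,\mathbb EU.$$
For small $\mu$ the last term can be absorbed. The second assertion follows on letting $\mu\to0$, since $U_j\to2w_jx_j^2$. $\square$

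The next lemma shows that an error in the couplings must be visible in the local fields. It replaces the one-dimensional inversion argument of [7].

**Lemma 2.4.** $\ \mathbb EW\lesssim\mathbb ED+I.$

*Proof.* This time let $z_j=w_j\tanh a_j$. By (4), $z_j^2\lesssim w_jd_j$. Formula (6), Lemma 2.3 and (5) give
$$\mathbb E\sum_{i,j}v_iA_{ji}\,\partial_iz_j=\mathbb E(z\cdot Ar)-\mathbb E(z\cdot A\delta)\lesssim\sqrt{\mathbb ED\,(\mathbb EW+I)}.$$

Let $\sigma^i$ be $\sigma$ with spin $i$ flipped. The product rule reads
$$\partial_iz_j=w_j(\sigma^i)\,\partial_i\tanh a_j+\tanh(a_j)\,\partial_iw_j.$$
Since $\partial_ia_j=A_{ji}$ is bounded and $|\partial_iw_j|\lesssim w_j|J_{ji}|$, there are $c_1,C_1>0$ such that
$$A_{ji}\,\partial_iz_j\ge c_1w_j(1-\tanh^2a_j)A_{ji}^2-C_1|z_j||J_{ji}A_{ji}|.$$
Multiply by $v_i$ and sum over $i$ and $j$. By (4), the terms containing $\tanh^2a_j$ contribute $O(D)$. The last terms contribute $O(\sum_j\sqrt{d_jw_jy_j})$, with $y_j$ as in (10). Hence
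$$\mathbb E\sum_{i,j}v_iw_jA_{ji}^2\lesssim\mathbb ED+\sqrt{\mathbb ED\,(\mathbb EW+I)}.$$
By (5), $\mathbb EW$ is at most a constant times the sum of $I$ and the left side. The lemma follows. $\square$

By Lemmas 2.2 and 2.4, we can fix $c_0\in(0,1)$ and $C_0$ such that
$$\Phi=\sum_i\varphi(\ell_i)+c_0W$$
satisfies, for every candidate and every $\nu$,
$$\mathbb E\Phi\le-\tfrac1{12}\mathbb ED+C_0I.\tag{14}$$
We also have $\varphi(x)-x\gtrsim\min\{x^2,1\}$ and $|\ell_i|\ge|q(\sigma_i,m_i')-q(\sigma_i,m_i)|=|e_i|/2$. So, for some $c>0$,
$$\Phi\ge L(\theta')+c\rho(\theta',\theta).\tag{15}$$

**Lemma 2.5.** *For all sufficiently small $\mu>0$,*
$$\mathbb E\sum_j\omega(m_j,\mu\,\partial_j\Phi)\lesssim\mu^2(\mathbb ED+I).$$

*Proof.* Fix $\sigma$ and $j$. Let the $j$th coordinate vary in $[-1,1]$, and denote derivatives in it by dots. For smooth $F$, we have $\partial_jF=\dot F(\sigma)+O(\sup|\ddot F|)$.

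For $i\ne j$, direct differentiation gives
$$\dot\ell_i=r_iA_{ij}-e_iJ'_{ij},\qquad\ddot\ell_i=-w_iJ_{ij}A_{ij}-\dot e_iJ'_{ij},$$
$$\dot e_i=w_iA_{ij}+(\operatorname{sech}^2m_i'-w_i)J'_{ij}.$$
We have $|\operatorname{sech}^2m_i'-w_i|\le2|e_i|$. By Gronwall's inequality, $e_i$ is $O(|e_i(\sigma)|+w_i(\sigma)|A_{ij}|)$ along the whole segment. Since $w_i\le2|r_i|$, it follows that
$$\sup\big(|\ddot\ell_i|+\dot\ell_i^{\,2}\big)\lesssim|r_i||A_{ij}|\big(|J_{ij}|+|J'_{ij}|\big)+|e_i|(J'_{ij})^2,\tag{16}$$
where the right side is evaluated at $\sigma$. The derivatives $\varphi'(x)=1+\tanh(x/2)$ and $\varphi''$ are bounded. So (16) also bounds the second derivative of $\varphi(\ell_i)$. Its first derivative is
$$r_iA_{ij}+r_i\tanh(\ell_i/2)A_{ij}-\varphi'(\ell_i)e_iJ'_{ij}.\tag{17}$$

Next put $p_i=w_i\sum_kw_k(A_{ik}^2+A_{ki}^2)$, so that $p_i\lesssim1$ and $\sum_ip_i=2W$. Then $\dot W=-2\sum_ip_it_iJ_{ij}$ and $\sup|\ddot W|\lesssim\sum_ip_iJ_{ij}^2$. Hence
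$$\sum_j(\partial_jW)^2\lesssim\sum_ip_i^2\lesssim W.$$

Adding the term $\partial_j\varphi(\ell_j)=2\bar a_j$, we obtain
$$\partial_j\Phi=2\bar a_j+(A^{\mathsf T}r)_j+\alpha_j+\alpha_j'.$$
Here $\alpha_j$ collects the errors bounded by the first term on the right of (16). The term $\alpha_j'$ collects the remaining errors, the last two terms of (17), and $c_0\partial_jW$. The Cauchy–Schwarz inequality gives
$$\alpha_j^2\lesssim\sum_i|r_i|A_{ij}^2\lesssim1.$$
The operator norm bounds and the inequality $|\ell_i|\le2|a_i|$ give
$$|\alpha'|^2\lesssim\sum_i\big(|r_i|\min\{a_i^2,1\}+e_i^2\big)+W.$$
Flipping $\sigma_i$ does not change $a_i$, and changes $w_j$ by a bounded factor. So (4) and (5) yield
$$\mathbb E\sum_jw_j\alpha_j^2+\mathbb E|\alpha'|^2\lesssim\mathbb ED+\mathbb EW+I.$$

By monotonicity, $\omega(m_j,\mu\partial_j\Phi)$ is at most
$$\omega(m_j,8\mu\bar a_j)+\omega(m_j,4\mu(A^{\mathsf T}r)_j)+\omega(m_j,4\mu\alpha_j)+\omega(m_j,4\mu\alpha_j').$$
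If $16\mu\le1$, then (8) bounds the first, third and fourth terms by constant multiples of $\mu^2d_j$, $\mu^2w_j\alpha_j^2$ and $\mu^2(\alpha_j')^2$. Lemma 2.3 handles the second term. Finally, Lemma 2.4 removes $\mathbb EW$ from the resulting bound. $\square$

For part (b) we need one more fact about a single spin.

**Lemma 2.6.** *Fix $m,y\in\mathbb R$, and let $g$ be a random variable with finitely many values. Put $\kappa(x)=\mathrm{KL}(q(\cdot,m+x)\|q(\cdot,m))$. Then*
$$\mathbb E\,\kappa(y+g)\le3\,\mathrm{KL}\big(\mathbb E\,q(\cdot,m+y+g)\,\big\|\,q(\cdot,m)\big)+2\,\mathbb E\,\omega(m,3g).$$

*Proof.* Let $\delta(x)=\tanh(m+x)-\tanh m$. Then $\kappa(x)=x\delta(x)-\Lambda(x)$ and $\kappa'(x)=x\delta'(x)$. Put $z=y/2$, $x=y+g$, and
$$F=z\delta(x)-\Lambda(z)=\kappa(z)+z(\delta(x)-\delta(z)).$$
If $|g|\le|z|$, then $x$ lies between $z$ and $3z$. Integrating $\kappa'$ from $z$ to $x$ gives $\kappa(x)\le3F$. If $|g|>|z|$, then $|x|\le3|g|$. In this case $\kappa(x)\le\omega(m,3g)$ and $3F\ge-\omega(m,3g)$. In both cases $\kappa(x)\le3F+2\omega(m,3g)$. Take expectations and apply (7) to the averaged law. $\square$

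*Proof of Theorem 2.1.* (a) By (15), it suffices to show that $\mathbb E_Pe^{\lambda\Phi}\le1$ for each candidate. Take $\nu\propto e^{\lambda\Phi}P$. Under $\nu$, the conditional law of $\sigma_j$ is $q(\cdot,m_j+\lambda\partial_j\Phi)$. By Lemma 2.5,
$$I\le\mathbb E_\nu\sum_j\omega(m_j,\lambda\partial_j\Phi)\lesssim\lambda^2(\mathbb E_\nu D+I).$$
For small $\lambda$ this gives $I\lesssim\lambda^2\mathbb E_\nu D$. Decreasing $\lambda$ if necessary, we get $\mathbb E_\nu\Phi\le0$ from (14). Jensen's inequality now gives
$$\frac1{\mathbb E_Pe^{\lambda\Phi}}=\mathbb E_\nu e^{-\lambda\Phi}\ge e^{-\lambda\mathbb E_\nu\Phi}\ge1.$$

(b) Both sides are continuous in $\nu$, so we may assume that $\nu$ has full support. Draw $\sigma\sim\nu$. Then draw $\theta'$ with probability proportional to $\pi(\theta')e^{\lambda\Phi_{\theta'}(\sigma)}$. Let $\mathbb E$ denote the joint expectation. Let $\nu_{\theta'}$ be the law of $\sigma$ given $\theta'$, and put $\bar I=\mathbb E\,I(\nu_{\theta'}\mid\theta)$.

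Under $\nu_{\theta'}$, the conditional law of $\sigma_j$ is $q(\cdot,m_j+y+\lambda\partial_j\Phi_{\theta'})$, where $y$ depends on the other spins but not on $\theta'$. Averaging this law over $\theta'$, given the other spins, returns the conditional law of $\sigma_j$ under $\nu$. Apply Lemma 2.6 given the other spins, and then apply Lemma 2.5 to each $\nu_{\theta'}$. This yields
$$\bar I\le3I(\nu\mid\theta)+2\,\mathbb E\sum_j\omega(m_j,3\lambda\partial_j\Phi_{\theta'})\le3I(\nu\mid\theta)+O(\lambda^2)(\mathbb ED+\bar I).$$
For small $\lambda$, it follows that $\bar I\le6I(\nu\mid\theta)+O(\lambda^2)\mathbb ED$. Now apply (14) to each $\nu_{\theta'}$. For small $\lambda$ we get
$$\mathbb E\Phi_{\theta'}(\sigma)\le-\tfrac1{12}\mathbb ED+C_0\bar I\le6C_0I(\nu\mid\theta).$$
Finally, by (15),
$$Z\le\log\sum_{\theta'}\pi(\theta')e^{\lambda\Phi_{\theta'}}=\lambda\,\mathbb E(\Phi_{\theta'}\mid\sigma)-\mathrm{KL}\big(\operatorname{Law}(\theta'\mid\sigma)\,\|\,\pi\big).$$
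Drop the last term and take expectations. $\square$

It remains to prove Theorem 1.3. From now on the data are independent samples from $P$, and $N\ge2$. The infinitesimal form of Theorem 2.1 gives the two moment bounds that we need.

**Lemma 2.7.** *Let $A$ be any matrix with zero diagonal, let $b\in\mathbb R^N$, and put $a=A\sigma+b$. Then*
$$\mathbb E_P\Big(\sum_ia_ir_i\Big)^2+\sum_{i,j}A_{ij}^2\,\mathbb E_P(w_iw_j)\lesssim\mathbb E_P\sum_iw_ia_i^2.$$

*Proof.* Apply Theorem 2.1(a), with $K+1$ in place of $K$, to $\theta'=\theta+s(A,b)$ for small $s$. Here
$$L=s\sum_ia_ir_i-\frac{s^2}2\sum_iw_ia_i^2+o(s^2),\qquad\rho\ge s^2\sum_{i,j}w_iw_jA_{ij}^2.$$
The linear term has mean zero. Compare the terms of order $s^2$. $\square$

Define $V_i=\sum_{j\ne i}1/\mathbb E_P(w_iw_j)$ and $V=\sum_iV_i$. Note that $V\ge N(N-1)$.

**Lemma 2.8.** *There is a constant $C$ such that, if $n\ge C\max\{V,\max_iV_i^{1.9}\}$, then the estimator (3) is well defined on an event $\Omega$ of probability at least $1-1/n$, and*
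$$\mathbb E\big(\mathbf 1_\Omega\,\mathrm{KL}(P\|\hat P)\big)\le CV/n.$$

*Proof.* We may assume that $n$ is a multiple of seven. The hypothesis allows us to take $n$ large and $V/n$ small.

*Step 1: the event $\Omega$.* Let $\mathcal H_i$ be the space of affine functions of $(\tau_j)_{j\ne i}$, with inner product $\langle u,v\rangle=\mathbb E_P(w_iuv)$ and norm $|\cdot|$. Write $u(\tau)=\langle u,z_{i,\tau}\rangle$. We claim that
$$|z_{i,\tau}|^2\lesssim V_i\qquad\text{for all }\tau\in[-1,1]^N.\tag{18}$$
Let $u$ have linear coefficients $u_j$. Lemma 2.7, applied to a single row, gives $\sum_ju_j^2\,\mathbb E_P(w_iw_j)\lesssim|u|^2$. Hence $\sum_j|u_j|\lesssim\sqrt{V_i}\,|u|$. Also, some configuration $\tau_0$ has $u(\tau_0)^2\le|u|^2/\mathbb E_Pw_i\le V_i|u|^2$. This proves (18).

Put
$$R=\max_{i,\tau}|z_{i,\tau}|\lesssim n^{5/19},\qquad\eta=C_1R\sqrt{\frac{\log n}n},\qquad\zeta=\eta+R\eta^2.$$
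Both $\eta$ and $\zeta$ are small for large $n$.

Fix $i$ and suppress it from the notation. For a measure $\mu$ on configurations, with $z=z_{i,\sigma}$, define a vector and three operators:
$$\xi=\int rz\,d\mu,\qquad T_0=\int(w\,z\otimes z-\mathrm{Id})\,d\mu,$$
$$T_1(u)=\frac12\int\tanh''(m)\,u\;z\otimes z\,d\mu,\qquad T_2(u,v)=\frac16\int\tanh'''(m)\,uv\;z\otimes z\,d\mu.$$
Each is linear in $\mu$, and $\xi$ and $T_0$ vanish at $\mu=P$. Let $\mu_1,\dots,\mu_7$ be the empirical measures of the groups. Let $\|u\|_\infty$ be the largest value of $|u(\sigma)|$ over the $n$ samples. Let $\Omega$ be the event that
$$\|T_0\|\le\eta,\qquad|\xi|\le\eta,\qquad\|\xi\|_\infty\le\eta\tag{19}$$
for every site and every group.

We use the matrix Bernstein inequality [17]. It states that independent centered symmetric $d\times d$ matrices $X_l$, with $\|X_l\|\le b$ and $\|\sum_l\mathbb EX_l^2\|\le v$, satisfy
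$$\mathbb P\Big\{\Big\|\sum_lX_l\Big\|>x\Big\}\le2d\exp\Big(-\frac{x^2}{2v+2bx/3}\Big).$$
It applies to vectors by symmetric dilation. The summands of $T_0$ have norm and second moment $O(R^2)$. The summands of $\xi$ have norm at most $2R$. For fixed $\tau$, the summands of $\xi(\tau)$ are bounded by $2R^2$ and have variance $|z_{i,\tau}|^2\le R^2$. When $\tau$ is itself a sample, we condition on it, and its own term contributes $O(R^2/n)$. A union bound gives $\mathbb P(\Omega)\ge1-1/n$ if $C_1$ is large.

*Step 2: expansion of each regression.* Work on $\Omega$, and take $\mu=\mu_S=|S|^{-1}\sum_{g\in S}\mu_g$. Then (19) holds for $\mu$. The first four derivatives of $\tanh$ are $O(w)$ within distance one of $m$. Hence
$$\|T_1(u)\|\lesssim\|u\|_\infty,\qquad\|T_2(u,v)\|\lesssim\|u\|_\infty\|v\|_\infty.\tag{20}$$
Similarly, if $|F|\le w|u(\sigma)|$ at each sample, then $|\int Fz\,d\mu|\lesssim|u|$, by the Cauchy–Schwarz inequality.

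The regression objective is strictly concave, since $\|T_0\|<1$. The function $m+u$ is its maximizer exactly when $u$ is a fixed point of
$$G(u)=u+\int\big(\sigma_i-\tanh(m+u)\big)z\,d\mu.$$
For $\|u\|_\infty\le1$, Taylor's formula gives
$$G(u)=\xi-T_0u-T_1(u)u-T_2(u,u)u+\int O(wu^4)\,z\,d\mu.\tag{21}$$
In particular, $|G(\xi)-\xi|\lesssim\eta^2$.

Consider the ball $|u-\xi|\le C_2\eta^2$. On it $\|u\|_\infty\lesssim\zeta$, so the derivative $\mathrm{Id}-\int\operatorname{sech}^2(m+u)\,z\otimes z\,d\mu$ of $G$ has norm $O(\zeta)$. For a suitable $C_2$, the map $G$ is therefore a contraction of this ball. Its fixed point is $\hat u=\hat m^S-m$. Define
$$u'=\xi-T_0\xi-T_1(\xi)\xi,\qquad u''=\xi-T_0u'-T_1(u')u'-T_2(\xi,\xi)\xi.$$
We may assume that $u'$ lies in the ball. By (21), $|G(\xi)-u'|\lesssim\eta^3$, and so $|\hat u-u'|\lesssim\zeta\eta^2$.

At each sample we have the pointwise bounds
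$$|u'^3-\xi^3|\lesssim\zeta^2|u'-\xi|,\qquad u'^4\lesssim\eta^3|\xi|+\zeta^3|u'-\xi|.$$
So (21) gives $|G(u')-u''|\lesssim\zeta^2\eta^2$. Using the contraction once more,
$$|\hat u-u''|\lesssim\zeta^2\eta^2.\tag{22}$$

*Step 3: the jackknife decouples the expansion.* Multiply out $u''$. It is a signed sum of boundedly many terms, each consisting of at most two operators applied to $\xi$. Each term has the form $M(\mu,\dots,\mu)$, where $M$ is multilinear with one argument for each occurrence of $\xi$ or of an operator $T$. The number $k$ of arguments is at most seven. Inclusion–exclusion gives
$$\sum_Sc_SM(\mu_S,\dots,\mu_S)=\frac1{7!}\sum_S(-1)^{7-|S|}\sum_{g_1,\dots,g_7\in S}M(\mu_{g_1},\dots,\mu_{g_k})=\frac1{7!}\sum_gM(\mu_{g_1},\dots,\mu_{g_k}),$$
where the last sum is over permutations $g$ of $\{1,\dots,7\}$. The same calculation gives $\sum_Sc_S=1$.

Let $a_i$ be the error of the affine function in (3). We have shown that, on $\Omega$ and up to the error (22), $a_i$ is a fixed linear combination of terms $B_i\,\xi_i(\mu_g)$. The coefficients and the group labels are the same for all sites. The operator $B_i$ *depends only on groups other than $g$*. By (19) and (20), $\|B_i\|\le1$ on $\Omega$. Replace $B_i$ by zero whenever its norm exceeds one. This changes nothing on $\Omega$, and it preserves independence from group $g$.

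*Step 4: the error in the energy.* Put $\epsilon=\sqrt{V/n}$, and fix a configuration $\tau$. The error in the exponent of $\hat P(\tau)$ is
$$X(\tau)=\sum_i\tau_i\,a_i(\tau/2).$$
The remainders (22) contribute at most a constant times
$$NR\zeta^2\eta^2\lesssim N\Big(\frac{R^5\log^2n}{n^2}+\frac{R^9\log^3n}{n^3}\Big)\lesssim\frac N{\sqrt n}\lesssim\epsilon.$$
Each term from Step 3 contributes
$$Y=\int\sum_ib_i(\sigma)r_i(\sigma)\,d\mu_g,\qquad b_i=\tau_iB_i^*z_{i,\tau/2},$$
and $|b_i|^2\lesssim V_i$ by (18).

Given the other groups, $Y$ is an average of $n/7$ independent centered variables. They are $O(V)$ by (18), and they have variance $O(V)$ by Lemma 2.7. As $\epsilon\le1$, Bernstein's inequality gives $\mathbb Ee^{c_1|Y|/\epsilon}\lesssim1$. By Hölder's inequality, there is $c_2>0$ such that
$$\mathbb E\big(\mathbf 1_\Omega\,e^{c_2|X(\tau)|/\epsilon}\big)\lesssim1\qquad\text{for every }\tau.$$
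For $\epsilon\le c_2$, comparison of power series gives $e^X-1-X\le(\epsilon/c_2)^2e^{c_2|X|/\epsilon}$. Finally,
$$\mathrm{KL}(P\|\hat P)=\log\sum_\tau P(\tau)e^{X(\tau)}-\sum_\tau P(\tau)X(\tau)\le\sum_\tau P(\tau)\big(e^{X(\tau)}-1-X(\tau)\big).$$
Taking expectations on $\Omega$ proves the lemma. $\square$

*Proof of Theorem 1.3.* Constants may now depend on $\beta$, $h$ and $p$. Write $\langle\cdot\rangle$ for Gibbs averages and $\mathbb E$ for averages over the couplings. By the standard norm bound for Gaussian matrices, $\|J\|\le K:=\max\{3\beta,1\}$ with probability tending to one.

Consider the Gibbs measure of the system with site $i$ deleted. The law of $(\sigma_j)_{j\ne i}$ has density proportional to $\cosh m_i$ with respect to it, and the normalizing constant is at least one. The deleted system is independent of row $i$ of $J$. Hence, for a standard Gaussian $g$ and every $s>0$,
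$$\mathbb E\langle\cosh^sm_i\rangle\le\mathbb E\cosh^{s+1}(h+\beta g)<\infty.\tag{23}$$

(a) By Jensen's inequality, $1/\langle w_iw_j\rangle\le\langle\cosh^2m_i\cosh^2m_j\rangle$. By (23), every moment of this quantity is bounded uniformly in $N$. So, outside an event of probability $p/2$, we have $\|J\|\le K$, $V\lesssim N^2$ and $\max_iV_i\le N^{1.01}$. Now apply Lemma 2.8 and Markov's inequality.

(b) The first inequality is standard. For the second we may reveal $h$ to the estimator. Write $H(P,Q)^2=\sum_\tau(\sqrt{P(\tau)}-\sqrt{Q(\tau)})^2$. Call $J$ *good* if $\|J\|\le K$ and $\sum_i\langle m_i^2\rangle\le MN$. By (23), $J$ is good with probability at least $1-p/2$ if $M$ is large.

Let $J$ be good. Let $J'$ be symmetric with zero diagonal and $\|J'\|\le K$, and let $P'$ be its Gibbs measure in the same field. Suppose that $H=H(P,P')\le1/2$. Two applications of Theorem 2.1(a) give $\mathbb E_Pe^{\lambda(L+cW)}\le1$ and $\mathbb E_{P'}e^{-\lambda L}\le1$. By the Cauchy–Schwarz inequality, $\sum_\tau\sqrt{PP'}\,e^{\lambda cW/2}\le1$. Since $\sum_\tau\sqrt{PP'}=1-H^2/2$, we get
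$$\sum_\tau\min\{P,P'\}\,W\lesssim H^2.$$

The measure $\min\{P,P'\}$ has mass at least $1/2$. At least $0.9N$ sites have $\langle m_i^2\rangle\le10M$. For two such sites, $P\{\max(m_i^2,m_j^2)>80M\}\le1/4$, and so $\sum_\tau\min\{P,P'\}\,w_iw_j\gtrsim1$. It follows that at least half of the $d=\binom N2$ pairs satisfy
$$|J_{ij}-J'_{ij}|\lesssim H/N.\tag{24}$$

Now condition on the samples and on $Q$. The logarithm of the posterior density of $J$ has second derivative at least $-(n+N/\beta^2)$ in each coordinate. Comparison with a Gaussian at the mode shows that the density of each coordinate, given all the others, is $O(\sqrt n)$.

Let $\epsilon=c_1N/\sqrt n$, with $c_1$ small. If no $J'$ as above has $H(P',Q)\le\epsilon$, then $H(P,Q)>\epsilon$ for every good $J$. Otherwise, fix one such $J'$. Every good $J$ with $H(P,Q)\le\epsilon$ then satisfies (24), with $H\le2\epsilon$, for at least half of the pairs. By the density bound and a union bound, this has posterior probability at most $2^d(C_3c_1)^{d/2}$, where $C_3$ does not depend on $c_1$. For small $c_1$ this tends to zero, which proves (b). $\square$
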